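\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Trap}{\mathrm{Trap}}

\begin{document}

\title[Geodesic traps without closed geodesics]{Geodesic traps of positive measure\\ without closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq4$, we construct a smooth Riemannian metric on $\R^n$ that is Euclidean outside a ball, traps a non-empty open set of geodesics, and has no closed geodesic. For $n\geq6$, the trapped geodesics can fill all but an arbitrarily small fraction of the unit tangent bundle of the ball. For $n\geq8$, they can moreover carry positive entropy with respect to the Liouville measure.
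\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Closed geodesics are usually found by means of topology. Every closed Riemannian manifold has one by the theorem of Lyusternik and Fet \cite{LF}, and recent preprints \cite{OAI,CDZ} provide infinitely many when the dimension is at least two and the fundamental group is finite. When the manifold is contractible, its free loop space gives no such information, and one may hope to obtain closed geodesics from recurrence instead. On surfaces, this hope is justified. An argument that goes back to Birkhoff \cite{Bir} shows that a Riemannian $2$-disk with convex boundary contains a closed geodesic as soon as some geodesic stays in it forever, and Bangert \cite{Ban} proved that every complete Riemannian plane of finite area has infinitely many closed geodesics. In the same spirit, Eliashberg and Hofer \cite{EH} showed that a Reeb flow on $\R^3$ that is standard at infinity and has a trapped orbit must have a periodic orbit.

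In higher dimension, a trapped orbit is not enough. Bangert and R\"ottgen \cite{BR} found a Riemannian $4$-ball with strictly convex boundary that contains a complete geodesic but no closed one. Geiges, R\"ottgen, and Zehmisch \cite{GRZ} then showed that the theorem of Eliashberg and Hofer fails in dimension at least five. In these examples, the bounded orbits form a set of measure zero. They leave open whether a closed geodesic must exist when the trapped geodesics have positive measure, which is the situation in which Poincar\'e's recurrence theorem applies to the Liouville measure, or at least when they form an open set. In this paper we answer both questions in the negative.

Let $g$ be a smooth Riemannian metric on $\R^n$ that coincides with the Euclidean one outside a closed round ball $K$. In particular, $g$ is complete and $\partial K$ is strictly convex. We denote by $S\R^n$ the unit tangent bundle of $g$, by $SK$ its restriction to $K$, and by $\mu$ the Liouville measure. The \emph{trapped set} $\Trap(g)$ consists of the vectors $v\in S\R^n$ whose geodesic $\gamma_v:\R\to\R^n$ is bounded. A geodesic through a point outside $K$ contains a Euclidean half-line, so $\Trap(g)$ is a compact invariant subset of $SK$. Closed geodesics are always understood to be non-constant.

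\begin{thm}\label{t:open}
For every $n\geq4$ there exists a smooth Riemannian metric $g$ on $\R^n$, Euclidean outside a ball, such that:
\begin{itemize}
\item[(i)] $g$ has no closed geodesic;
\item[(ii)] $\Trap(g)$ has non-empty interior in $S\R^n$.
\end{itemize}
\end{thm}

With two more dimensions, the trap can be made almost perfect.

\begin{thm}\label{t:full}
For every $n\geq6$ and $\epsilon\in(0,1)$ there exists a smooth Riemannian metric $g$ on $\R^n$, Euclidean outside a ball $K$, such that:
\begin{itemize}
\item[(i)] $g$ has no closed geodesic;
\item[(ii)] the interior of $\Trap(g)$ has measure at least $(1-\epsilon)\,\mu(SK)$;
\item[(iii)] if $n\geq8$, the geodesic flow on $\Trap(g)$ has positive entropy with respect to the normalized restriction of $\mu$.
\end{itemize}
\end{thm}

Point~(ii) cannot hold with $\epsilon=0$, since an open set of geodesics leaves $K$. Point~(iii) is in contrast with the case of surfaces, where positive entropy produces closed geodesics by a theorem of Katok \cite{Kat}. As we recalled above, Theorem~\ref{t:open} is false for $n=2$. Our construction does not cover $n=3$, and we do not know what happens in that dimension. To our knowledge, the theorems give the first compact Riemannian manifolds with convex boundary that have a trapped set of positive measure and no closed geodesic.

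It has been known since the work of Weinstein \cite{Wei} that closed geodesics may avoid an open subset of the unit tangent bundle. The difficulty lies in joining such a region to the Euclidean metric without creating closed geodesics in the transition. We control the transition with a vector field $X$ whose flow expands the metric. This is a classical device: it gives an escape function in the sense of Morawetz, Ralston, and Strauss \cite{MRS}, and the example of Bangert and R\"ottgen also rests on a convexity property that degenerates along the trapped geodesics. The new point is that we let the expansion vanish on a region with non-empty interior. There, $X$ is a Killing field without recurrent orbits. We therefore need translation-invariant metrics without closed geodesics in which an open set of geodesics has no drift in the direction of the translation. We obtain one such metric from the round sphere, and another one from a Heisenberg group. In both cases, periodicity is destroyed by an irrational identification. The first identification is modeled on the surfaces of revolution of Tannery \cite[Chapter~4]{Bes}, with an irrational cone angle in place of a rational one. The second is in the spirit of Zehnder's irrational symplectic tori \cite{Zeh}.

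\subsection{Organization of the paper}
In Section~\ref{s:traps} we show how to implant a compact piece of a translation-invariant metric into Euclidean space without creating closed geodesics. In Section~\ref{s:four} we apply this to a quotient of the round sphere and prove Theorem~\ref{t:open}. In Section~\ref{s:six} we apply it to a warped Heisenberg metric and prove Theorem~\ref{t:full}.

\section{The construction of geodesic traps}\label{s:traps}

\subsection{The escape function}

The following observation is well known.

\begin{lem}\label{l:escape}
Let $X$ be a vector field on a Riemannian manifold $(M,g)$. Assume that the Lie derivative $\Lie_Xg$ is positive semi-definite everywhere, and positive definite outside a subset $Q\subset M$. Then every closed geodesic of $g$ is contained in $Q$.
\end{lem}

\begin{proof}
Along any geodesic $\gamma$ we have
\[
\tfrac{\diff}{\diff t}\,g(X,\dot\gamma)=g(\nabla_{\dot\gamma}X,\dot\gamma)=\tfrac12(\Lie_Xg)(\dot\gamma,\dot\gamma)\geq0.
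\]
If $\gamma$ is closed, the function $g(X,\dot\gamma)$ is periodic and non-decreasing, hence constant. Thus $(\Lie_Xg)(\dot\gamma,\dot\gamma)\equiv0$. Since $\dot\gamma$ never vanishes, $\gamma$ lies in $Q$.
\end{proof}

\subsection{Implanting a translation-invariant metric}

We call \emph{model} of dimension $n$ a Riemannian manifold $(\R\times B,h)$, not necessarily complete, such that:
\begin{itemize}
\item $B$ is diffeomorphic to an open subset of $\R^{n-1}$;
\item $h$ is invariant under the translations of the coordinate $s\in\R$;
\item $h$ has no closed geodesic.
\end{itemize}
The metric $h$ is not required to be a product.

\begin{prop}\label{p:implant}
Let $(\R\times B,h)$ be a model of dimension $n$, let $C\subset B$ be compact, and set $V_C:=\vol([0,1]\times C,h)$. There exists $V_0>0$ with the following property. For every $T>0$ there is a smooth Riemannian metric $g$ on $\R^n$, Euclidean outside a ball $K$, and an open embedding $\iota:\R\times B\to\R^n$ such that:
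\begin{itemize}
\item[(i)] $\iota^*g$ and $h$ have the same $1$-jet at every point of $Q:=[-T,T]\times C$;
\item[(ii)] $g$ has no closed geodesic;
\item[(iii)] $\vol(K,g)\leq 2T(V_C+1)+V_0$.
\end{itemize}
\end{prop}

By point~(i), a curve contained in $Q$ is a geodesic of $h$ if and only if its image under $\iota$ is a geodesic of $g$.

\begin{proof}
We regard $B$ as an open subset of $S^{n-1}$, and we identify $\R\times S^{n-1}$ with $\R^n\setminus\{0\}$ by means of $(s,\theta)\mapsto e^s\theta$. This defines $\iota$. The Euclidean metric becomes $e^{2s}g_0$, where $g_0$ is the product of $\diff s^2$ and the round metric. The vector field $\partial_s$ extends to the radial vector field $X$ on $\R^n$. A Riemannian metric $g$ on $\R\times S^{n-1}$ is the same as a smooth family $g_s$, $s\in\R$, of inner products on the vector bundle $E:=\R\oplus TS^{n-1}$ over $S^{n-1}$, and in these terms $\Lie_Xg=\partial_sg_s$.

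We first replace $h$ by an inner product on the whole of $E$, still denoted by $h$, that agrees with the original one over a neighborhood of $C$. We can arrange that
\begin{equation}\label{e:slab}
\vol([0,1]\times S^{n-1},h)\leq V_C+1.
\end{equation}
Indeed, it suffices to multiply any extension by a smooth function $S^{n-1}\to(0,1]$ that equals $1$ near $C$ and is sufficiently small outside a sufficiently small neighborhood of $C$.

Next, we build two caps that do not depend on $T$. Let $\beta:\R\to[0,1]$ be a smooth non-decreasing function that vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. We denote dual inner products by a star. For $A>0$ and $\sigma\in\R$, we define inner products $k^\pm_\sigma$ on $E$ by
\begin{align*}
k^+_\sigma&:=(1-\beta(\sigma-1))\,h+A\,\beta(\sigma)\,e^{2\sigma}g_0,\\
(k^-_\sigma)^*&:=(1-\beta(\sigma-1))\,h^*+A\,\beta(\sigma)\,e^{2\sigma}g_0^*.
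\end{align*}
In each right-hand side, the $\sigma$-derivative of the second summand is positive definite for all $\sigma>0$, while that of the first summand vanishes unless $\sigma\in[1,2]$. We can therefore fix $A$ so large that both right-hand sides have positive definite derivative for all $\sigma>0$. Passing to the dual reverses the sign of the derivative, and so
\begin{gather*}
k^\pm_\sigma=h\ \text{ for }\sigma\leq0,\qquad
\pm\,\partial_\sigma k^\pm_\sigma>0\ \text{ for }\sigma>0,\\
k^\pm_\sigma=(Ae^{2\sigma})^{\pm1}g_0\ \text{ for }\sigma\geq2.
\end{gather*}
Given $T>0$, we set
\[
k_s:=\begin{cases}
k^+_{s-T}&\text{if }s\geq0,\\
k^-_{-s-T}&\text{if }s\leq0.
\end{cases}
\]
This family is smooth. It equals $h$ for $|s|\leq T$, and $\partial_sk_s>0$ for $|s|>T$. On each of the regions $\{s\leq-T-2\}$ and $\{s\geq T+2\}$, it is a constant multiple of the Euclidean metric. In particular, it defines a smooth metric $k$ on the whole of $\R^n$. Let $K$ be the ball $\{s\leq T+2\}\cup\{0\}$. The total $k$-volume $V_1$ of the regions $\{s\leq-T\}$ and $\{T\leq s\leq T+2\}$ is finite and independent of $T$. By~\eqref{e:slab},
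\[
\vol(K,k)\leq2T(V_C+1)+V_1.
\]

It remains to make the expansion strict everywhere outside $Q$. Let $f:S^{n-1}\to[0,1]$ be a smooth function whose zero set is exactly $C$. Let $\tau:\R\to\R$ be a smooth function supported in $(-T-2,T+2)$ such that $\tau'>0$ on $[-T-1,T+1]$. We set
\[
g_s:=k_s+\lambda\,\tau(s)\,f\,h.
\]
Here $\lambda>0$ is chosen so small that $g$ is a Riemannian metric, $\vol(K,g)\leq\vol(K,k)+1$, and
\[
\partial_sg_s=\partial_sk_s+\lambda\,\tau'(s)\,f\,h
\]
is positive definite on the compact set $\{T+1\leq|s|\leq T+2\}$. This gives point~(iii) with $V_0:=V_1+1$. Since $f$ is non-negative, both $f$ and $\diff f$ vanish on $C$, which gives point~(i).

For $|s|\leq T+1$, both summands of $\partial_sg_s$ are positive semi-definite. The first is definite when $|s|>T$, and the second is definite over $S^{n-1}\setminus C$. For $|s|\geq T+2$ and at the origin, we have $\Lie_Xg=2g$. Hence $\Lie_Xg$ is positive semi-definite on $\R^n$ and positive definite outside $Q$. By Lemma~\ref{l:escape}, a closed geodesic of $g$ would lie in $Q$, and by point~(i) it would be a closed geodesic of the model. This proves point~(ii).

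Finally, $g$ is a constant multiple of the Euclidean metric outside $K$. A linear rescaling of the coordinates of $\R^n$ makes this constant equal to $1$.
\end{proof}

\section{The case of dimension at least four}\label{s:four}

\subsection{A quotient of the round sphere}

Let $n\geq4$. We consider the unit sphere $S^{n+1}\subset\C^3\times\R^{n-4}$, with coordinates $(z_0,z_1,z_2,w)$, and we write $z_j=r_je^{i\varphi_j}$. We set
\[
P:=\big\{(r_0,r_1,r_2,w)\in S^{n-2}\ \big|\ r_0,r_1,r_2>0,\ \ r_1^2<r_0^2+r_2^2\big\},
\]
and we denote by $g_P$ its round metric. Polar coordinates define a local isometry
\begin{equation}\label{e:polar}
\Big(P\times\R^3,\ g_P+\sum_{j=0}^2r_j^2\,\diff\varphi_j^2\Big)\longrightarrow S^{n+1}.
\end{equation}
The Killing field $Z:=\partial_{\varphi_0}+\partial_{\varphi_1}+\partial_{\varphi_2}$ generates a free and proper action of $\R$ on $P\times\R^3$. The quotient is $P\times\R^2$, with coordinates
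\[
s:=\varphi_2-\varphi_0,\qquad u:=\varphi_1-\varphi_0
\]
on the second factor. We equip it with the metric that makes the projection a Riemannian submersion. This metric is invariant under the translations of $s$ and $u$. For $n=4$, it is locally the Fubini--Study metric of $\C P^2$.

We now leave $s$ real, and we take $u$ modulo $1$ rather than modulo $2\pi$. This gives a metric $h$ on $\R\times B$, where $B:=P\times\R/\Z$, that is invariant under the translations of $s$.

\begin{lem}\label{l:model1}
$(\R\times B,h)$ is a model of dimension $n$.
\end{lem}

\begin{proof}
The set $P$ is open in a hemisphere of $S^{n-2}$, and $\R^{n-2}\times\R/\Z$ is diffeomorphic to $\R^{n-3}\times(\R^2\setminus\{0\})$. Hence $B$ is diffeomorphic to an open subset of $\R^{n-1}$.

Assume by contradiction that $h$ has a closed geodesic of unit speed and period $\ell>0$. We lift it to $P\times\R^2$, and then horizontally to $P\times\R^3$. We obtain a geodesic $(r(t),w(t),\varphi(t))$, defined for all $t\in\R$ and orthogonal to $Z$, such that
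\begin{equation}\label{e:closing}
r(t+\ell)=r(t),\qquad s(t+\ell)=s(t),\qquad u(t+\ell)-u(t)\in\Z.
\end{equation}
Its image under~\eqref{e:polar} is a great circle, so that $z_j(t)=a_j\cos t+b_j\sin t$ for some $a_j,b_j\in\C$. The angular momenta $J_j:=r_j^2\dot\varphi_j=\mathrm{Im}(\overline{a_j}\,b_j)$ are constant, and the orthogonality to $Z$ reads
\begin{equation}\label{e:horizontal}
J_0+J_1+J_2=0.
\end{equation}
Since $z_j$ never vanishes, $a_j$ and $b_j$ are linearly independent over $\R$. Thus $J_j\neq0$, and $z_j$ runs along an ellipse centered at the origin. If $\sigma_j\in\{\pm1\}$ denotes the sign of $J_j$, we have $\varphi_j(t+\pi)=\varphi_j(t)+\sigma_j\pi$, and therefore
\begin{equation}\label{e:drift}
s(t+\pi)-s(t)=(\sigma_2-\sigma_0)\pi,\qquad
u(t+\pi)-u(t)=(\sigma_1-\sigma_0)\pi.
\end{equation}
The function $s$ is periodic, so $\sigma_2=\sigma_0$. By~\eqref{e:horizontal}, $\sigma_1=-\sigma_0$.

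Each function $r_j^2$ is a linear combination of $1$, $\cos2t$, and $\sin2t$. If one of them is not constant, its minimal period is $\pi$, and $\ell=m\pi$ for some integer $m\geq1$. Equation~\eqref{e:drift} then gives $u(t+\ell)-u(t)=\pm2\pi m$. Since $\pi$ is irrational, this contradicts~\eqref{e:closing}.

If instead all the $r_j$ are constant, each $\dot\varphi_j$ is constant, and hence equal to $\sigma_j$. Equation~\eqref{e:horizontal} becomes $r_1^2=r_0^2+r_2^2$, which is excluded by the definition of $P$.
\end{proof}

\subsection{Geodesics without drift}

By~\eqref{e:drift}, the drift in the direction of $s$ only depends on the signs of the angular momenta. This is why it can vanish on an open set.

\begin{lem}\label{l:open}
There exist a non-empty open set $W$ of unit tangent vectors of $(\R\times B,h)$ and a compact subset of $\R\times B$ such that the geodesic of every $v\in W$ is defined on $\R$ and contained in that subset.
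\end{lem}

\begin{proof}
Consider the curve in $\C^3\times\R^{n-4}$ given by $w=0$ and
\[
z_0(t)=\tfrac13(2\cos t+i\sin t),\qquad
z_1(t)=\tfrac23e^{-it},\qquad
z_2(t)=\tfrac13(\cos t+2i\sin t).
\]
Along it, $r_0^2+r_2^2=\tfrac59$ and $r_1^2=\tfrac49$. Since it lies on $S^{n+1}$ and satisfies $\ddot z=-z$, it is a great circle of unit speed. Its projection $(r,w)$ stays in $P$, and
\[
(J_0,J_1,J_2)=\big(\tfrac29,-\tfrac49,\tfrac29\big).
\]
In particular~\eqref{e:horizontal} holds, so a lift of this great circle to $P\times\R^3$ projects to a geodesic of $h$. Let $v_0$ be its initial velocity.

Every unit tangent vector $v$ of $\R\times B$ close to $v_0$ has a horizontal lift close to that of $v_0$, and hence determines a great circle close to the one above. If $v$ ranges over a sufficiently small open neighborhood $W$ of $v_0$, the projections $(r,w)$ of these great circles stay in a fixed compact subset of $P$, and their angular momenta have signs $(+,-,+)$. The corresponding geodesics of $h$ are thus defined on $\R$. By~\eqref{e:drift}, their coordinate $s$ is $\pi$-periodic. After shrinking $W$, it is therefore uniformly bounded. Since $u$ takes values in the circle $\R/\Z$, the lemma follows.
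\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:open}]
We choose $T>0$ and a compact set $C\subset B$ such that the interior of $Q=[-T,T]\times C$ contains the compact set of Lemma~\ref{l:open}. By Lemma~\ref{l:model1}, we can apply Proposition~\ref{p:implant}. The resulting metric $g$ is Euclidean outside a ball and has no closed geodesic. The embedding $\iota$ is isometric on the interior of $Q$, so $\diff\iota(W)$ is a non-empty open subset of $S\R^n$ contained in $\Trap(g)$.
\end{proof}

\section{The case of dimension at least six}\label{s:six}

\subsection{A warped Heisenberg metric}

In the model of Section~\ref{s:four}, the geodesics with $\sigma_2\neq\sigma_0$ drift away, and they have positive measure. We now describe a model in which almost every geodesic is bounded. It relies on the familiar fact that the geodesics of a Heisenberg group with non-zero central momentum project to circles, see for instance~\cite{Kap}.

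Let $n\geq6$. We fix a closed Riemannian manifold $(N,g_N)$ of dimension $n-6$: a point if $n=6$, a circle if $n=7$, and the product $\Sigma\times\T^{n-8}$ of a closed orientable surface of curvature $-1$ and a flat torus if $n\geq8$. In the plane with coordinates $(y,z)$, we consider the lattice
\[
\Gamma:=\Z\,(1,0)+\Z\,(\sqrt2,1).
\]
The only element of $\Gamma$ with $y=0$ is the origin. We set
\[
B:=\R^3\times(\R^2/\Gamma)\times N,
\]
with coordinates $(x,\xi,w)$ on the first factor. We equip $\R\times B$ with the metric
\[
h:=\diff s^2+\diff x^2+\diff\xi^2+\diff w^2+b(w)^2(\diff y^2+g_N)+c(w)^2(\diff z+x\,\diff s+\xi\,\diff y)^2,
\]
where
\[
b(w):=2+\tanh w,\qquad c(w):=\frac1{1+w^2}.
\]
Its geodesic flow is generated by the Hamiltonian $H$ given by
\begin{equation}\label{e:H}
2H=p_x^2+p_\xi^2+p_w^2+(p_s-xp_z)^2+\frac{(p_y-\xi p_z)^2+|p_N|^2}{b(w)^2}+\frac{p_z^2}{c(w)^2},
\end{equation}
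where $p_N$ is the component of the momentum along $N$, and its norm is taken with respect to $g_N$. The functions $p_s$, $p_y$, $p_z$, and $|p_N|$ are first integrals. Hamilton's equations give $\dot s=p_s-xp_z$ and $\dot y=(p_y-\xi p_z)/b^2$, and then
\begin{equation}\label{e:larmor}
\dot p_x=p_z\,\dot s,\qquad \dot p_\xi=p_z\,\dot y.
\end{equation}
The first of these two identities will prevent any drift in the direction of $s$. The second will prevent the geodesics from closing up.

\begin{lem}\label{l:model2}
$(\R\times B,h)$ is a model of dimension $n$.
\end{lem}

\begin{proof}
The manifold $\R\times N$ is diffeomorphic to an open subset of $\R^{n-5}$. This is clear when $N$ is a point or an orientable surface. The property persists when $N$ is multiplied by a circle, since $\R^k\times S^1$ is diffeomorphic to an open subset of $\R^{k+1}$ for all $k\geq1$. Moreover, $\R^2\times(\R^2/\Gamma)$ is diffeomorphic to $(\R^2\setminus\{0\})^2$. Hence $B$ is diffeomorphic to an open subset of $\R^{n-1}$. The metric $h$ is clearly invariant under the translations of $s$.

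Assume by contradiction that $h$ has a closed geodesic of unit speed and period $\ell>0$. We denote by $\Delta$ the increment of a coordinate over one period, so that $\Delta s=0$ and $(\Delta y,\Delta z)\in\Gamma$.

Suppose that $p_z\neq0$. Since $p_\xi$ is periodic, \eqref{e:larmor} implies $\Delta y=0$. By our choice of $\Gamma$, we also have $\Delta z=0$. On the other hand, Hamilton's equations give
\[
p_s\Delta s+p_y\Delta y+p_z\Delta z
=\int_0^\ell\Big((p_s-xp_z)^2+\frac{(p_y-\xi p_z)^2}{b^2}+\frac{p_z^2}{c^2}\Big)\,\diff t>0,
\]
which is a contradiction.

Suppose now that $p_z=0$. The velocities $\dot s=p_s$, $\dot x=p_x$, and $\dot\xi=p_\xi$ are then constant, and they vanish by periodicity. Furthermore,
\[
\ddot w=\big(p_y^2+|p_N|^2\big)\,\frac{b'(w)}{b(w)^3}.
\]
Since $b'>0$ and $w$ is periodic, we infer that $p_y=0$ and $p_N=0$, and then that $p_w=\dot w=0$. This contradicts $2H=1$.
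\end{proof}

\begin{lem}\label{l:bounded}
Let $\delta\in(0,1)$. Every unit speed geodesic of $h$ with $|p_z|\geq\delta$ is defined on $\R$, and for all $t\in\R$ it satisfies
\[
\max\big\{|w(t)|,\ |s(t)-s(0)|,\ |x(t)-x(0)|,\ |\xi(t)-\xi(0)|\big\}\leq6/\delta.
\]
\end{lem}

\begin{proof}
Each summand in~\eqref{e:H} is at most $1$, and $b\leq3$. Therefore
\[
|p_z|(1+w^2)\leq1,\qquad |p_s-xp_z|\leq1,\qquad |p_y-\xi p_z|\leq3,\qquad |p_x|\leq1.
\]
The first three inequalities give the bounds for $w$, $x$, and $\xi$. By~\eqref{e:larmor}, the function $p_x-p_zs$ is constant, and so the fourth gives the bound for $s$. The geodesic thus stays in a compact set, and is defined for all times.
\end{proof}

\subsection{The measure of the trapped set}

\begin{proof}[Proof of Theorem~\ref{t:full}(i--ii)]
The Riemannian volume of $h$ has density $b(w)^{n-5}c(w)$ with respect to $\diff s\,\diff x\,\diff\xi\,\diff w\,\diff y\,\diff z\,\diff\vol_N$. This density only depends on $w$, and it is integrable over $\R$. Hence there is a constant $m\in(0,\infty)$ such that, for every box $I\subset\R^3$, the region $\{(s,x,\xi)\in I\}$ has volume $m\,|I|$. The unit tangent vectors over this region have Liouville measure $\omega\,m\,|I|$, where $\omega$ is the volume of the unit sphere $S^{n-1}$.

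For a unit tangent vector $v$, we have $p_z=h(v,\partial_z)=c(w)\kappa$, where $\kappa$ is the component of $v$ along the unit vector $\partial_z/c(w)$. The proportion $\eta(\delta)$ of the unit vectors over $\{(s,x,\xi)\in I\}$ that satisfy $|p_z|\leq\delta$ is therefore independent of $I$. By dominated convergence, $\eta(\delta)\to0$ as $\delta\to0$. We fix $\delta\in(0,1)$ with $\eta:=\eta(\delta)<\epsilon$, and we set $D:=6/\delta$. We then fix $R>D$ so large that
\begin{equation}\label{e:R}
(1-\eta)\,\frac{4m(R-D)^2}{4mR^2+1}>1-\epsilon.
\end{equation}

We apply Proposition~\ref{p:implant} to the model of Lemma~\ref{l:model2}, with $T>D$ and
\[
C:=[-R,R]^3\times(\R^2/\Gamma)\times N.
\]
We obtain a metric $g$ without closed geodesics that is Euclidean outside a ball $K$. Since $V_C\leq4mR^2$, we have
\[
\mu(SK)\leq\omega\big(2T(4mR^2+1)+V_0\big),
\]
where $V_0$ does not depend on $T$.

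Let $W$ be the open set of the unit tangent vectors of $h$ such that
\[
|p_z|>\delta,\qquad |s|<T-D,\qquad |x|<R-D,\qquad |\xi|<R-D.
\]
By Lemma~\ref{l:bounded}, the geodesic of each $v\in W$ stays in a compact subset of the interior of $Q=[-T,T]\times C$, where $\iota$ is an isometry. We can thus regard $W$ as an open subset of $S\R^n$ contained in $\Trap(g)$. Its measure is
\[
\mu(W)=8\,\omega\,m\,(1-\eta)(R-D)^2(T-D).
\]
By~\eqref{e:R}, we have $\mu(W)\geq(1-\epsilon)\,\mu(SK)$ for all sufficiently large $T$.
\end{proof}

\subsection{The entropy of the trapped set}

We will use Pesin's formula \cite{Pes} in the following form, for which see also \cite{Man}. If a smooth diffeomorphism of a closed manifold preserves a probability measure $\nu$ that is absolutely continuous with respect to the volume, then its entropy with respect to $\nu$ is the $\nu$-integral of the sum of the positive Lyapunov exponents.

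\begin{proof}[Proof of Theorem~\ref{t:full}(iii)]
Let $n\geq8$, and let $g$ and $W$ be as in the previous subsection. We denote by $\nu$ the normalized restriction of $\mu$ to the compact invariant set $\Trap(g)$. We multiply the geodesic vector field by a compactly supported function that equals $1$ near $SK$, and we identify the opposite faces of a large cube in $\R^n$. This gives a smooth flow on a closed manifold that coincides with the geodesic flow near $\Trap(g)$. Its time-$1$ map preserves $\nu$. By Pesin's formula, it suffices to find a positive Lyapunov exponent at almost every point of $W$.

Let $(q,p_\Sigma)\in T^*\Sigma$ be the components of the position and of the momentum along $\Sigma$. The norm $|p_\Sigma|$ is a first integral, and it is non-zero at almost every point of $W$. By~\eqref{e:H}, the equations for all the other variables involve $(q,p_\Sigma)$ only through $|p_\Sigma|$. Moreover,
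\[
(q(t),p_\Sigma(t))=\Phi^{\rho(t)}(q(0),p_\Sigma(0)),\qquad
\rho(t):=\int_0^t\frac{\diff t'}{b(w(t'))^2},
\]
where $\Phi$ is the geodesic flow on $T^*\Sigma$. Notice that $\rho(t)\geq t/9$ for $t\geq0$. We vary $(q(0),p_\Sigma(0))$ along its unstable horocycle, and we keep the other initial data fixed. This changes neither $|p_\Sigma|$ nor the function $\rho$. Since $\Sigma$ has curvature $-1$, the corresponding solution of the linearized flow grows at least like $\exp(|p_\Sigma|\,t/9)$. The largest Lyapunov exponent is therefore positive almost everywhere on $W$, and $\nu(W)>0$.
\end{proof}

\end{document}
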